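\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}

\begin{document}

\title{The Krug--Meakin law for last-passage percolation on a cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Krug and Meakin predicted that a random interface on a ring of $L$ sites grows at a speed which differs from its speed on the line by an amount of order $1/L$, with a coefficient proportional to the second derivative of the speed with respect to the tilt. This has been verified for exactly solvable models. We prove it, up to multiplicative constants, for last-passage percolation with general independent weights, including all bounded continuous distributions.
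\end{abstract}

\section{Introduction}

In 1990, Krug and Meakin~\cite{KM} made a prediction about how a finite substrate affects the speed of a randomly growing interface. Let $\lambda(u)$ be the speed of a one-dimensional interface with tilt $u$ on the infinite line, and let $\lambda_L(u)$ be its speed on a ring of $L$ sites. For models in the Kardar--Parisi--Zhang class they argued that
\begin{equation}\label{eq:KM}
\lambda(u)-\lambda_L(u)\approx\frac{A(u)\,\lambda''(u)}{2L},
\end{equation}
where $A(u)\in(0,\infty)$ is the variance per unit length of the stationary interface. The formula has become a standard tool in numerical studies of growth; see~\cite{Krug,KMH}. Its derivation takes for granted that the stationary interface is Brownian on large scales.

In this paper we consider last-passage percolation, that is, the directed polymer at zero temperature. The heights start at $\xi_0\equiv0$ and evolve by
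\begin{equation}\label{eq:growth}
\xi_{t+1}(x)=\omega_{t+1}(x)+\max\big\{\xi_t(x),\,\xi_t(x-1)+u\big\},
\end{equation}
where the $\omega_t(x)$ are independent copies of a random variable $\omega$. Subtracting $ux$ from the heights removes $u$ from the rule and tilts the interface instead. We write $\lambda_L(u)$ for the limit of $\E[\xi_t(0)]/t$ when $x$ ranges over $\Z/L\Z$, and $\lambda(u)$ for the limit when $x$ ranges over $\Z$. The function $\lambda$ is convex, with slope increasing from $0$ to $1$. Its distributional second derivative is therefore a probability measure, which we denote by $\nu$.

We make two assumptions on the weights.
\begin{description}
\item[(A)] After adding a constant to $\omega$, we have $\omega\ge0$ and
$$
\Pr(\omega>s+t)\le\Pr(\omega>s)\,\Pr(\omega>t)\quad\text{for all }s,t\ge0.
$$
\item[(B)] $\Pr(\omega>\lambda(0))>0$.
\end{description}
The inequality in (A) is known in reliability theory as \emph{new better than used}. Every bounded distribution satisfies (A), since it can be shifted into an interval of the form $[b,2b]$. So do the geometric distributions and all log-concave densities on $[0,\infty)$. Assumption (B) excludes degenerate cases such as constant weights. By~\eqref{eq:moment} below, it holds whenever $\omega$ is unbounded or attains its essential supremum with probability less than $1/2$.

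\begin{thm}\label{thm:main}
Assume {\rm(A)} and {\rm(B)}. Then $\lambda_L\le\lambda$, and for every $R>0$ there are constants $0<c\le C<\infty$ with the following properties.
\begin{enumerate}
\item[\rm(a)] For every compact interval $I\subset(-R,R)$, with interior $I^\circ$,
$$
c\,\nu(I^\circ)\le\liminf_{L\to\infty}L\int_I(\lambda-\lambda_L)\,du\le\limsup_{L\to\infty}L\int_I(\lambda-\lambda_L)\,du\le C\,\nu(I).
$$
\item[\rm(b)] At every $u\in(-R,R)$ where $\lambda$ has a second-order Taylor expansion,
$$
c\,\lambda''(u)\le\liminf_{L\to\infty}L\big(\lambda(u)-\lambda_L(u)\big)\le\limsup_{L\to\infty}L\big(\lambda(u)-\lambda_L(u)\big)\le C\,\lambda''(u).
$$
\end{enumerate}
\end{thm}

Since $\nu$ has total mass one, part (a) shows that the correction, averaged over any sufficiently large interval of tilts around zero, is of order exactly $1/L$. This requires no hypothesis on the limit shape. By convexity, part (b) applies to almost every $u$, and gives~\eqref{eq:KM} with $A(u)$ replaced by positive and finite bounds. There are two things that we do not prove. We do not show that $L(\lambda-\lambda_L)$ converges, so the constant in~\eqref{eq:KM} is not identified. Nor do we show that $\lambda''(u)$ is positive at any particular $u$, which is a form of the curvature problem for the limit shape.

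The earlier results of this precision that we know of depend on exact solvability. For unit exponential weights the model is equivalent to the exclusion process on a ring, whose uniform stationary measure gives $\lambda_L(0)=2-1/L$. For the continuum polymer on a circle the correction was computed by Brunet and Derrida~\cite{BD}; see Gu and Komorowski~\cite{GK} for a rigorous treatment of that model. For general weights, polynomial upper bounds can be obtained from concentration inequalities and the method of Alexander~\cite{Alexander}, but these do not reach the exponent $1$.

There has been recent progress on other aspects of non-solvable models. Janjigian, Rassoul-Agha and Sepp\"al\"ainen~\cite{JRS} proved differentiability of the last-passage shape function, and improved fluctuation bounds for rotationally invariant first-passage percolation appear in~\cite{AB,BSS}. Spece~\cite{Spece} reports on two unrefereed drafts which claim a variance of order $n^{2/3}$ for certain continuum metrics. The first is entitled \emph{Two sources and the fluctuation scale in planar first-passage percolation}. We know these drafts only through that report and use none of their results. The idea of measuring fluctuations through competing sources should nevertheless be credited to the first of them, and the methods may overlap.

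Our proof uses no fluctuation estimates. When the cylinder is unrolled, the growth becomes a competition between infinitely many types, one for each period. We cut along the interface between two neighboring types and glue the sides back together with a different period. The argument has three steps.

\begin{description}
\item[Step (i)] Pull the two sides apart by one site. The gap contains independent weights, and these offer a chance of improvement at every place where a change of order $1/L$ in the tilt makes the optimal path cross the interface. This bounds $\lambda_{L+1}-\lambda_L$ from below by a second difference of $\lambda_L$.
\item[Step (ii)] Push the two sides together by one site. Two types may now claim the same site, but a change of order $1/L$ in the tilt makes one of the claims redundant. This gives a corresponding upper bound.
\item[Step (iii)] The two bounds say that $\lambda_L$ evolves in $L$ like a solution of a heat equation with diffusion coefficient of order $L^{-2}$. Sum over $L$, using a maximum principle for the pointwise statement.
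\end{description}

Several ingredients are borrowed. Transferring weights from a quotient graph along an exploration goes back to Benjamini and Schramm~\cite{BS}, and the path-crossing argument to Alm and Wierman~\cite{AW}. Ahlberg, Deijfen and Hoffman~\cite{ADH} combined path crossing with independent trials in an unexplored region, as we do in step (i). For exponential weights, step (ii) is a version of the identification by Ferrari and Pimentel~\cite{FP} of a competition interface with a second-class particle.

Section 2 introduces general cylinders and the competition process. Steps (i) and (ii) are carried out in Sections 3 and 4, and step (iii) in Section 5.

\section{Preliminaries}

Adding a constant to the weights changes neither $\lambda-\lambda_L$, $\nu$ nor (B), so we assume that the shift in (A) has been made. If $\Pr(\omega>t)\le1/2$, then (A) gives $\Pr(\omega>kt)\le2^{-k}$. We may therefore fix $\theta>0$ with $\E e^{\theta\omega}<\infty$.

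A \emph{path} of length $n$ is a sequence $\gamma=(z^0,\dots,z^n)$ in $\Z^2$ with steps $e_1$ or $e_2$. Its weight is $W(\gamma)=\sum_{j=1}^n\omega(z^j)$, and $X(\gamma)$ is its number of $e_1$-steps. Let $H_n(u)$ be the maximum of $W+uX$ over paths of length $n$ from the origin. For integers $M,N\ge1$, put
$$
v=(N,-M)\quad\text{and}\quad\ell(z)=Mz_1+Nz_2.
$$
An \emph{$(M,N)$-environment} is a field of weights that is constant on each class of $\Z^2/\Z v$, with independent copies of $\omega$ on different classes. In such an environment we set
$$
\lambda_{M,N}(u):=\limsup_{n\to\infty}H_n(u)/n.
$$
Since $\ell$ is constant on classes and strictly increasing along paths, a path meets each class at most once. By Kolmogorov's zero--one law, $\lambda_{M,N}(u)$ is thus almost surely constant. A union bound over paths gives
\begin{equation}\label{eq:moment}
\E e^{\theta H_n(0)}\le e^{\theta\Lambda n},\qquad\Lambda:=\theta^{-1}\log\big(2\,\E e^{\theta\omega}\big),
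\end{equation}
and the same bound holds for independent weights on $\Z^2$. In particular $H_n(0)/n$ is uniformly integrable. The function $\lambda_{M,N}$ is convex, non-decreasing and $1$-Lipschitz, and
\begin{equation}\label{eq:basic}
u^+\le\lambda_{M,N}(u)\le\Lambda+u^+,\qquad\lambda_{M,N}(u)=u+\lambda_{N,M}(-u),
\end{equation}
where the identity comes from interchanging the coordinates.

When $M=N=L$, the coordinates $x=z_1$ and $t=z_1+z_2$ identify the environment with that of~\eqref{eq:growth} on the ring, and $H_n(u)/n\to\lambda_L(u)$ almost surely and in $L^1$. This follows from Kingman's theorem applied to the maximum over the $L$ starting classes, since any class can be reached from any starting point after $L$ steps. Hence $\lambda_{L,L}=\lambda_L$. For independent weights on $\Z^2$ we have $H_n(u)/n\to\lambda(u)$ almost surely and in $L^1$, by the shape theorem~\cite{Martin}. In both settings $\E H_n(u)$ is superadditive, and the two expectations agree for $n<L$. Consequently
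\begin{equation}\label{eq:liminf}
\liminf_{L\to\infty}\lambda_L(u)\ge\lambda(u).
\end{equation}

For $h\in\R^2$, let $W_h(\gamma)=W(\gamma)-h\cdot(z^n-z^0)$. We call $h$ \emph{stable} for $(M,N)$ if, in an $(M,N)$-environment, $W_h$ is almost surely bounded above over all paths from the origin. The same is then true of paths from any given finite set. For $h=(s-u,s)$ we have $W_h=W+uX-sn$, so this vector is stable if $s>\lambda_{M,N}(u)$ and is not stable if $s<\lambda_{M,N}(u)$.

We next define the competition process in an $(M,N)$-environment. For integers $n\ge0$, the \emph{front}
$$
F_n=\{z:n-M-N<\ell(z)\le n\}
$$
has exactly one site on each diagonal $z_1-z_2=d$. We order its sites by $d$. Consecutive sites then differ by $e_1$ or $-e_2$, and translation by $v$ moves each site $M+N$ places forward. Fix a number $a$, called the \emph{twist}. Give each $z\in F_0$ the \emph{type} and the value
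$$
K(z)=\Big\lfloor\frac{z_1-z_2}{M+N}\Big\rfloor,\qquad G(z)=aK(z).
$$
For $\ell(z)>0$ define recursively
$$
S(z)=\max\{G(z-e_1),G(z-e_2)\},\qquad G(z)=S(z)+\omega(z).
$$
The site attaining the maximum is the \emph{parent} of $z$, with ties resolved in favor of $z-e_2$, and $z$ inherits the type of its parent. Then
$$
K(z+v)=K(z)+1\quad\text{and}\quad G(z+v)=G(z)+a.
$$

Let $\T$ be the set of sites of type $0$. It contains exactly one site from each class on which $K$ is defined. The $M+N$ sites of $\T\cap F_0$ are called \emph{roots}. Following parents from $z\in\T$ yields a path in $\T$ from a root to $z$. We call it the \emph{branch} to $z$, and its weight is $G(z)$. Every path from the origin to a site $z$ has weight at most $G(z)$, and $G(z)-h\cdot z$ is $v$-periodic when $a=h\cdot v$. Hence
\begin{equation}\label{eq:criterion}
\text{if $a=h\cdot v$ and $\sup_{z\in\T}\big(G(z)-h\cdot z\big)<\infty$ a.s., then $h$ is stable for $(M,N)$.}
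\end{equation}

The types are ordered from left to right.

\begin{lma}\label{lma:order}
Whenever the types involved are defined, each of the differences
$$
K(z+e_1)-K(z),\qquad K(z)-K(z+e_2),\qquad K(z-e_2)-K(z-e_1)
$$
equals $0$ or $1$.
\end{lma}

\begin{proof}
The type is non-decreasing along $F_0$. We obtain $F_n$ from $F_{n-1}$ by replacing $z-e_1-e_2$ with $z$, for each $z$ with $\ell(z)=n$. The neighbors of $z$ in $F_n$ are $z-e_1$ and $z-e_2$. They belong to both fronts, and $z$ takes the type of one of them. By induction, the type is non-decreasing along every front. It increases by exactly one in $M+N\ge2$ places. Each of the three pairs in the statement lies in a common front, at most two places apart.
\end{proof}

We shall explore $\T$ in two different orders. Let $Q$ be the set of sites with $\ell>0$ that can be reached by a path from a root. Put $\bar G=G$ on $\T$ and $\bar G=-\infty$ elsewhere, and note that $\bar G$ is deterministic outside $Q$. An enumeration of $Q$ is \emph{admissible} if every $z$ comes after those of the sites
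\begin{equation}\label{eq:four}
z-e_1,\qquad z-e_2,\qquad z-e_1+v,\qquad z-e_2-v
\end{equation}
that lie in $Q$. For instance, any enumeration by increasing $\ell$ is admissible. Write $\F_z$ for the $\sigma$-algebra generated by the values of $\bar G$ at the sites before $z$.

\begin{lma}\label{lma:explore}
For an admissible enumeration, $\{z\in\T\}\in\F_z$. On this event $S(z)$ is $\F_z$-measurable, and the conditional law of $\omega(z)$ given $\F_z$ is that of $\omega$.
\end{lma}

\begin{proof}
By Lemma~\ref{lma:order}, $z\in\T$ is possible only if the types of $z-e_1$ and $z-e_2$ are $(0,0)$, $(-1,0)$ or $(0,1)$. The site $z-e_1$ has type $-1$ precisely when $z-e_1+v\in\T$, and its value is then $\bar G(z-e_1+v)-a$. The site $z-e_2$ has type $1$ precisely when $z-e_2-v\in\T$, and its value is then $\bar G(z-e_2-v)+a$. So the values of $\bar G$ at the sites~\eqref{eq:four} determine whether $z\in\T$, and in that case also $S(z)$.

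Thus $\bar G$ can be computed along the enumeration by a procedure which reads $\omega(z)$ only after finding that $z\in\T$. Distinct sites of $\T$ lie in distinct classes, so each weight is read at most once. This proves the last assertion.
\end{proof}

\section{An insertion lemma}

The aim of this section is the following lower bound. The constant $\alpha$ in it is positive by (B).

\begin{lma}\label{lma:insert}
Let $\alpha=\frac13\E(\omega-\lambda(0))^+$. For all $L\ge1$ and $u\in\R$,
$$
\lambda_{L+1}(u)\ge\tfrac12\big[\lambda_L(u-\alpha/L)+\lambda_L(u+\alpha/L)\big].
$$
\end{lma}

We first show that $\T$ fits into a wider cylinder. In this section, let $v'=v+e_1$. Define a $v'$-periodic field $\omega'$ as follows. For each $z\in\T\cap Q$, the class of $z$ modulo $v'$ receives the weight $\omega(z)$. All remaining classes receive new independent weights.

\begin{lma}\label{lma:embed}
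No two sites of $\T$ are congruent modulo $v'$. If $z\in\T$ and $z+e_1\notin\T$, then the class of $z+e_1$ modulo $v'$ does not meet $\T$. The field $\omega'$ is an $(M,N+1)$-environment. Moreover, $\lambda_{M,N}$ is non-decreasing in $M$ and $N$, and $\lambda_L\uparrow\lambda$ uniformly on compact sets.
\end{lma}

\begin{proof}
A site $y-kv'$ belongs to $\T$ precisely when $K(y-ke_1)=k$. Let $z\in\T$. By Lemma~\ref{lma:order}, types are non-decreasing along rows, so $K(z-ke_1)=k$ is impossible for $k\ge1$. This is the first claim. If also $z+e_1\notin\T$, then $K(z+e_1-ke_1)$, where defined, is at most $0$ for $k\ge1$ and at least $1$ for $k\le0$. This is the second claim.

Explore $\T$ by increasing $\ell$. Fix bounded functions $\varphi_c$, indexed by finitely many classes $c$ modulo $v'$. At each stage, form the product over $c$ of $\varphi_c(\omega'(c))$ if $c$ has already received a weight, and of $\E\varphi_c(\omega)$ if it has not. By Lemma~\ref{lma:explore} and the first claim, these products form a bounded martingale. Its limit is the conditional expectation of $\prod_c\varphi_c(\omega'(c))$ given the original environment. Hence $\E\prod_c\varphi_c(\omega'(c))=\prod_c\E\varphi_c(\omega)$, which is the third claim.

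Suppose that $h$ is stable for $(M,N+1)$, and take $a=h\cdot v$. Branches have the same weight in $\omega'$ as in $\omega$, and they start from finitely many roots. So $G(z)-h\cdot z$ is bounded above on $\T$, and $h$ is stable for $(M,N)$ by~\eqref{eq:criterion}. This gives $\lambda_{M,N}\le\lambda_{M,N+1}$, and monotonicity in $M$ follows from~\eqref{eq:basic}. The same argument, with classes modulo $v'$ replaced by single sites of $\Z^2$, gives $\lambda_{M,N}\le\lambda$. Together with~\eqref{eq:liminf} and the Lipschitz property, this proves the convergence.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lma:insert}]
By~\eqref{eq:basic} we may assume that $u\ge0$. Put $\eta=\alpha/L$ and fix
$$
s<\tfrac12\big[\lambda_L(u-\eta)+\lambda_L(u+\eta)\big].
$$
Since $\lambda_{L+1}\ge\lambda_{L,L+1}$, it suffices to show that $h=(s-u,s)$ is not stable for $(L,L+1)$. The function $\psi(x)=\E(\omega-x)^+$ is non-increasing and $1$-Lipschitz, and $s-u\le\lambda(u+\eta)-u\le\lambda(0)+\alpha$. Hence $\psi(s-u)\ge2\alpha$, and
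\begin{equation}\label{eq:psi}
\psi(s-u+\sigma)\ge\tfrac12\psi(s-u+\sigma)\ge\alpha-\sigma/2\quad\text{for all }\sigma\ge0.
\end{equation}

Consider the competition process with $M=N=L$ and twist $a=-(u-\eta)L$. Then $\hat G(z):=G(z)+(u-\eta)z_1$ is $v$-periodic. By Lemma~\ref{lma:order}, the set $\T$ meets each line $A_t=\{z:z_1+z_2=t\}$, $t\ge0$, in $L$ consecutive sites. For a path $\gamma=(z^0,\dots,z^k)$ starting on one of these lines, define its \emph{slack} by
$$
\sigma(\gamma)=\sum_{j=1}^k\big(S(z^j)-G(z^{j-1})\big)=G(z^k)-G(z^0)-W(\gamma).
$$
Each term of the sum is non-negative. The slack is unchanged by translation by $v$, and it vanishes on branches.

Fix $n\ge1$, and let $z^*$ maximize $\hat G$ over $\T\cap A_n$. Let $\Gamma$ be a path attaining $H_n(u+\eta)$, let $z'$ be its endpoint, and put $m=K(z')$. Then $z_1'\le z_1^*+(m+1)L$, and
$$
H_n(u-\eta)\le\hat G(z^*),\qquad H_n(u+\eta)=\hat G(z')-\sigma(\Gamma)+2\eta z_1'.
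$$
As $\hat G(z')\le\hat G(z^*)$, we obtain
\begin{equation}\label{eq:target}
\tfrac12\big[H_n(u-\eta)+H_n(u+\eta)\big]\le G(z^*)+uz_1^*+\alpha(m+1)-\sigma(\Gamma)/2.
\end{equation}

We now cut $\Gamma$ into pieces which can be used independently of each other. By Lemma~\ref{lma:order}, the type changes by at most one in each step of $\Gamma$, and it can increase only in an $e_1$-step. For $1\le i\le m-1$, let $t_i$ be the last time at which $\Gamma$ has type $i-1$. Let $t_i'$ be the first time after $t_i$ at which the next step of $\Gamma$ leads to type $i+1$. Then $t_i<t_i'$, and $t_i'\le t_j$ for $j>i$. Let $\beta_i$ be the part of $\Gamma$ between times $t_i$ and $t_i'$, translated by $-iv$, and put $\sigma_i=\sigma(\beta_i)$. These parts have no steps in common, so $\sum_i\sigma_i\le\sigma(\Gamma)$.

The path $\beta_i$ starts at a site $y_i$ of type $-1$, moves to $y_i+e_1$, and from there on stays in $\T$. It ends at a site $q_i$ for which $q_i+e_1$ has type $1$. By Lemma~\ref{lma:order},
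$$
K(y_i+e_2)\le-1\quad\text{and}\quad K(q_i+e_1-e_2)\ge1.
$$
Thus $y_i+e_1$ is the leftmost site of $\T\cap A_{t_i+1}$, and $q_i$ is the rightmost site of $\T\cap A_{t_i'}$. From one line $A_t$ to the next, the horizontal distance between two paths changes by at most one. It follows that \emph{every branch which reaches $A_{t_i'}$ meets $\beta_i$}.

Given $J=\{i_1<\dots<i_k\}\subset\{1,\dots,m-1\}$, we build a path $\Gamma_J$ as follows. Begin with the branch to $y_{i_1}+v\in\T$. Follow $\beta_{i_1}$ until it meets the branch to $y_{i_2}+v$, and follow that branch to its end, both translated by $v$. Continue in the same way with $\beta_{i_2}$, translating by $2v$, and so on. After $\beta_{i_k}$, use the branch to $z^*$. If $J$ is empty, $\Gamma_J$ is the branch to $z^*$. The path $\Gamma_J$ has length $n$ and leads from a root $r\in A_0$, with $0\le r_1<L$, to $z^*+kv$. Its slack is at most $\sum_{i\in J}\sigma_i$. Since $a+uL=\alpha>0$, this gives
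$$
W(\Gamma_J)+uX(\Gamma_J)\ge G(z^*)+uz_1^*-uL-\sum_{i\in J}\sigma_i.
$$

The path $\Gamma_J$ consists of $k+1$ consecutive portions, lying in $\T+jv$ for $j=0,\dots,k$. Translate portion $j$ by $je_1$, so that it lies in $\T+jv'$ and has the same weights in $\omega'$ as it had in $\omega$. Portions $j-1$ and $j$ are now separated horizontally by a single site, congruent modulo $v'$ to $x_{i_j}$, where
$$
x_i:=y_i+v+e_1.
$$
Filling in these sites gives a path from $r$ of length at most $2n$. Its value of $W_h$ in the environment $\omega'$ is at least
$$
G(z^*)+uz_1^*-uL-sn+\sum_{i\in J}\big(\omega'(x_i)-(s-u)-\sigma_i\big).
$$
Choose $J$ to be the set of indices for which the summand is positive, and let $V_n$ be the resulting value of $W_h$.

The site $x_i$ has type $1$, while $x_i-e_1\in\T$. By Lemma~\ref{lma:embed}, the weight $\omega'(x_i)$ is therefore one of the new ones, and its conditional law given the original environment is that of $\omega$. By~\eqref{eq:psi}, the conditional expectation of the last sum is
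$$
\sum_{i=1}^{m-1}\psi(s-u+\sigma_i)\ge\alpha(m-1)-\sigma(\Gamma)/2,
$$
and this inequality holds trivially when $m\le1$. Comparing with~\eqref{eq:target}, we find
$$
\E V_n\ge\tfrac12\E\big[H_n(u-\eta)+H_n(u+\eta)\big]-sn-uL-2\alpha.
$$
By the choice of $s$, it follows that $\liminf\E V_n/n>0$.

The environment $\omega'$ does not depend on $n$. If $h$ were stable for $(L,L+1)$, the sequence $V_n$ would thus be almost surely bounded above. Since $V_n^+/n$ is uniformly integrable by~\eqref{eq:moment}, we would get $\limsup\E V_n/n\le0$, a contradiction.
\end{proof}

\section{A deletion lemma}

For the upper bound we pass from $L+1$ to $L$ in two stages, through the function
$$
\lambda_{L+1/2}:=\lambda_{L,L+1}.
$$
By Lemma~\ref{lma:embed}, it lies between $\lambda_L$ and $\lambda_{L+1}$.

\begin{lma}\label{lma:delete}
Let $R>0$ and $B=3\Lambda+2+2R$. For $L\ge2$, $|u|\le R$ and $\eta=B/L$,
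\begin{align}
\lambda_{L+1/2}(u)&\le\tfrac12\big[\lambda_L(u-\eta)+\lambda_{L+1/2}(u+\eta)\big],\label{eq:del1}\\
\lambda_{L+1}(u)&\le\tfrac12\big[\lambda_{L+1/2}(u+\eta)+\lambda_{L+1}(u-\eta)\big].\label{eq:del2}
\end{align}
\end{lma}

In this section, let $N\ge2$ and $v'=v-e_1$. Several sites of $\T$ may be congruent modulo $v'$, so $\T$ does not fit into the narrower cylinder. The next lemma shows that, for a suitable twist, the surplus weights bring no advantage. It is here that the inequality in (A) is needed.

\begin{lma}\label{lma:fold}
Consider the competition process with twist $a$ in an $(M,N)$-environment. If $h'$ is stable for $(M,N-1)$ and $h'\cdot v'\ge a$, then $G(z)-h'\cdot z$ is almost surely bounded above on $\T$.
\end{lma}

\begin{proof}
The function $\ell'(z)=Mz_1+(N-1)z_2$ is constant on classes modulo $v'$, and each of its sublevel sets meets $Q$ in finitely many sites. Enumerate $Q$ one class at a time, by increasing $\ell'$, and within each class by decreasing $z_1$. This enumeration is admissible. Indeed, the third site in~\eqref{eq:four} is $z+v'$, which precedes $z$ in its class, and the other three have smaller $\ell'$.

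For a class $c$ modulo $v'$, put
\begin{align*}
Y(c)&=\max\{G(z)-h'\cdot z:z\in\T\cap c\},\\
P(c)&=\max\{Y(c-e_1)-h_1',\ Y(c-e_2)-h_2'\},
\end{align*}
where the maximum of the empty set is $-\infty$. The value $P(c)$ is measurable with respect to the $\sigma$-algebra $\F_c$ generated by the exploration before it reaches $c$.

Suppose that $c$ contains no root. The parent of a site of $\T$ lies in $\T$, so
\begin{equation}\label{eq:start}
S(z)-h'\cdot z\le P(c)\quad\text{for all }z\in\T\cap c.
\end{equation}
In particular, $Y(c)=-\infty$ if $P(c)=-\infty$. We claim that at most one $z\in\T\cap c$ satisfies $G(z)-h'\cdot z>P(c)$. Suppose that $z$ and $y=z-kv'$ both lie in $\T$, with $k\ge1$. Then $y+kv=z+ke_1$. Since the weights are non-negative, $G(z)\le S(z+ke_1)=S(y)+ka$. Using $h'\cdot v'\ge a$ and~\eqref{eq:start}, we get
$$
G(z)-h'\cdot z\le S(y)-h'\cdot y+k(a-h'\cdot v')\le P(c).
$$
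So only the leftmost site of $\T\cap c$ can exceed $P(c)$, which proves the claim.

For $z\in\T\cap c$, put $\rho(z)=P(c)-S(z)+h'\cdot z$. This quantity is non-negative by~\eqref{eq:start}, and it is determined by $\F_z$. For $t\ge0$, Lemma~\ref{lma:explore} and (A) give
\begin{align*}
\Pr\big(Y(c)>P(c)+t\mid\F_c\big)&\le\sum_{z\in c}\Pr\big(z\in\T,\ \omega(z)>\rho(z)+t\mid\F_c\big)\\
&\le\Pr(\omega>t)\sum_{z\in c}\Pr\big(z\in\T,\ \omega(z)>\rho(z)\mid\F_c\big)\\
&\le\Pr(\omega>t),
\end{align*}
since by the claim the events in the second sum are disjoint.

Thus, given the past, the amount by which $Y(c)$ exceeds $P(c)$ is stochastically dominated by $\omega$. We apply the quantile coupling to the classes one after another, and give independent weights to classes which contain a root or miss $Q$. On an enlarged probability space, this produces an $(M,N-1)$-environment $\omega'$ such that
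$$
Y(c)\le\omega'(c)+\max\{Y(c-e_1)-h_1',\ Y(c-e_2)-h_2'\}
$$
for every class $c$ without a root.

Iterate this inequality, starting from a class with $Y(c)>-\infty$. The value of $\ell'$ decreases at each step and is bounded below on $\T$, so we arrive at a class $c_0$ containing a root. We obtain $Y(c)\le Y(c_0)+W_{h'}(\gamma)$, where $\gamma$ is a path from that root, evaluated in $\omega'$. There are finitely many roots, each $Y(c_0)$ is finite, and $h'$ is stable for $(M,N-1)$. Hence $\sup_cY(c)<\infty$ almost surely.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lma:delete}]
Let $N=L+1$ and $M\in\{L,L+1\}$. For $\eps\in(0,1)$, put
\begin{align*}
s'&=\lambda_{M,N-1}(u-\eta)+\eps,& h'&=(s'-u+\eta,\,s'),\\
s''&=\lambda_{M,N}(u+\eta)+\eps,& h''&=(s''-u-\eta,\,s'').
\end{align*}
Then $h'$ is stable for $(M,N-1)$, and $h''$ is stable for $(M,N)$. Let $h=(h'+h'')/2$ and $a=h\cdot v$. By~\eqref{eq:basic}, we have $h_1'\le\Lambda+1+R+\eta$ and $s'-s''\ge-\Lambda-2\eta$. Therefore
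\begin{align*}
2(h'\cdot v'-a)&=2N\eta+(N-M)(s'-s'')-2h_1'\\
&\ge2(L-1)\eta-(3\Lambda+2+2R)\ \ge\ 0.
\end{align*}

By Lemma~\ref{lma:fold}, the function $G(z)-h'\cdot z$ is bounded above on $\T$. So is $G(z)-h''\cdot z$, because $G(z)$ is the weight of a branch and $h''$ is stable for $(M,N)$. Taking the average and using~\eqref{eq:criterion}, we see that $h$ is stable for $(M,N)$. Letting $\eps\to0$ gives
$$
\lambda_{M,N}(u)\le\tfrac12\big[\lambda_{M,N-1}(u-\eta)+\lambda_{M,N}(u+\eta)\big].
$$
For $M=L$ this is~\eqref{eq:del1}. For $M=L+1$, apply it at $-u$ and use the identity in~\eqref{eq:basic} to obtain~\eqref{eq:del2}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Fix $R$, let $\alpha$ and $B$ be as in Lemmas~\ref{lma:insert} and~\ref{lma:delete}, and write $D_L=\lambda-\lambda_L$. By Lemma~\ref{lma:embed},
$$
D_L=\sum_{j\ge L}(\lambda_{j+1}-\lambda_j)\ge0.
$$
For a convex function $f$ with second derivative measure $\nu_f$, let
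$$
\Delta_\eta f(u):=f(u+\eta)+f(u-\eta)-2f(u)=\int(\eta-|x-u|)^+\,\nu_f(dx).
$$
This is non-negative and non-decreasing in $\eta$.

\begin{proof}[Proof of part {\rm(a)} of Theorem~\ref{thm:main}]
Lemma~\ref{lma:insert} says that $\lambda_{j+1}-\lambda_j\ge\frac12\Delta_{\alpha/j}\lambda_j$. For the other direction, let $\eta=B/j$, and apply~\eqref{eq:del1} at $u+\eta$ and~\eqref{eq:del2} at $u-\eta$. For $u\in I$ and large $j$ this gives
$$
\lambda_{j+1}(u)-\lambda_j(u)\le\Delta_\eta\lambda_{j+1/2}(u+\eta)+\Delta_\eta\lambda_{j+1}(u-\eta).
$$
The kernel $(\eta-|x|)^+$ has integral $\eta^2$ and is supported in $[-\eta,\eta]$. The convex functions $\lambda_j$ and $\lambda_{j+1/2}$ converge to $\lambda$, so their second derivatives converge vaguely to $\nu$. Integrating over $I$, we conclude that
$$
\tfrac12\alpha^2\nu(I^\circ)-o(1)\le j^2\int_I(\lambda_{j+1}-\lambda_j)\,du\le2B^2\nu(I)+o(1)
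$$
as $j\to\infty$. It remains to sum over $j\ge L$.
\end{proof}

For part (b) we begin with the upper bound. We prove it at nearby tilts as well, since that will be needed for the lower bound.

\begin{lma}\label{lma:upper}
Suppose that $\lambda$ has a second-order Taylor expansion at $u_0\in(-R,R)$, and put $\kappa=\lambda''(u_0)$. Then, for every fixed $x\in\R$,
$$
\limsup_{L\to\infty}L\,D_L\big(u_0+xL^{-1/2}\big)\le48B^2\kappa.
$$
\end{lma}

\begin{proof}
Let $p$ be the Taylor polynomial, and fix $\kappa_1>\kappa$. Choose $U=[u_0-\delta,u_0+\delta]\subset(-R,R)$ so small that $\lambda(u)-p(u)\le\kappa_1(u-u_0)^2/4$ on $U$. Put $w=u_0+xL^{-1/2}$ and
$$
\phi(u)=p(u)+\kappa_1(u-w)^2,
$$
so that $\phi''\le3\kappa_1$. As $L\to\infty$, we have $\lambda(w)-\phi(w)=o(1/L)$ and, uniformly on $U$,
\begin{equation}\label{eq:touch}
\lambda(u)-\phi(u)\le-\tfrac12\kappa_1(u-w)^2+o(1/L).
\end{equation}
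For $|u-u_0|\le4|x|L^{-1/2}$ this follows from the Taylor expansion. For the remaining $u$ it follows from the choice of $U$, since then $|u-u_0|\le\frac43|u-w|$.

For $j\in\{L,L+\frac12,L+1,\dots\}$, let $m_j=\max_U(\lambda_j-\phi)$. We have $\lambda_L\le\lambda_j\le\lambda$, and $\lambda_L\to\lambda$ uniformly on $U$. By~\eqref{eq:touch}, all these maxima are therefore attained in the middle half of $U$ when $L$ is large. For an integer $j\ge L$, apply~\eqref{eq:del1} at a point where $m_{j+1/2}$ is attained, and~\eqref{eq:del2} at a point where $m_{j+1}$ is attained. Since $\Delta_\eta\phi=\phi''\eta^2$, we get
$$
m_{j+1/2}\le m_j+3\kappa_1B^2/j^2\quad\text{and}\quad m_{j+1}\le m_{j+1/2}+3\kappa_1B^2/j^2.
$$
As $\lim_jm_j\ge\lambda(w)-\phi(w)$, summation yields
$$
m_L\ge-\big(6\kappa_1B^2+o(1)\big)/L.
$$

Let $u_1$ be a point where $m_L$ is attained. By~\eqref{eq:touch}, $(u_1-w)^2\le(12B^2+o(1))/L$. The convexity of $\lambda_L$, together with~\eqref{eq:touch} at $2u_1-w$, now gives
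\begin{align*}
\lambda_L(w)&\ge2\lambda_L(u_1)-\lambda_L(2u_1-w)\\
&\ge2m_L+2\phi(u_1)-\phi(2u_1-w)-o(1/L)\\
&=2m_L+\phi(w)-\phi''\,(u_1-w)^2-o(1/L)\\
&\ge\lambda(w)-\big(48\kappa_1B^2+o(1)\big)/L.
\end{align*}
Finally, let $\kappa_1\downarrow\kappa$.
\end{proof}

\begin{proof}[Proof of part {\rm(b)} of Theorem~\ref{thm:main}]
The upper bound is Lemma~\ref{lma:upper} with $x=0$. For the lower bound, let $\eps_j$ be independent uniform signs, and put $Z_L=\alpha\sum_{j\ge L}\eps_j/j$. The series converges in $L^2$ and $\lambda_L$ is Lipschitz, so iterating Lemma~\ref{lma:insert} gives $\lambda(u)\ge\E\lambda_L(u+Z_L)$. Since $Z_L$ is symmetric, it follows that for every $\eta>0$,
$$
D_L(u)\ge\tfrac12\E\,\Delta_{|Z_L|}\lambda_L(u)\ge\tfrac12\Pr(|Z_L|\ge\eta)\,\Delta_\eta\lambda_L(u).
$$
Take $\eta=10BL^{-1/2}$. By the Taylor expansion and Lemma~\ref{lma:upper} with $x=\pm10B$,
$$
\Delta_\eta\lambda_L(u)\ge\Delta_\eta\lambda(u)-D_L(u+\eta)-D_L(u-\eta)\ge\frac{(100-96)B^2\lambda''(u)-o(1)}{L}.
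$$
By the Lindeberg central limit theorem, $L^{1/2}Z_L/\alpha$ converges in law to a standard normal variable $\mathcal N$. Hence
$$
\liminf_{L\to\infty}L\,D_L(u)\ge2B^2\,\Pr\big(|\mathcal N|\ge10B/\alpha\big)\,\lambda''(u),
$$
which completes the proof.
\end{proof}

\end{document}
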